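\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=500pt,textheight=650pt,centering]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\M}{\mathbb M}
\newcommand{\1}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\Cov}{\operatorname{Cov}}

\title{Local limit theorems and spatial moments\\
for the critical contact process and oriented percolation\\
under the triangle condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sakai and Slade bounded all spatial moments of the critical two-point function
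$\tau_t(x)$ for sufficiently spread-out versions of the contact process, oriented
percolation and lattice trees. For the first two models in dimensions $d>4$, we
determine the asymptotics of $\tau_t(x)$ itself, for every symmetric step
distribution of finite variance for which the triangle condition holds.
No small parameter is required, and the nearest-neighbour contact process in high
dimensions is included. We prove a pointwise local limit theorem, and we prove that
the $s$-th spatial moment has Gaussian asymptotics exactly when the step
distribution has a finite $s$-th moment. For finite-range models we obtain Gaussian
upper and lower bounds, and an asymptotic formula for $\tau_t(x)$ at every velocity
$x/t$ in the interior of the possible range. The proof constructs an exact renewal
structure for the ancestral path of an infected site. For spread-out lattice trees
in dimensions $d>8$, a separate short argument gives a pointwise Gaussian upper bound.
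\end{abstract}

\section{Introduction and results}

\subsection{Introduction}

Above four spatial dimensions, the critical contact process and critical oriented
percolation are expected to resemble critical branching random walk. In particular,
the probability $\tau_t(x)$ that $x$ is infected at time $t$ should behave like a
heat kernel. The lace expansion has confirmed this in averaged forms. Central limit
theorems were proved in \cite{NY95,HS03,HS04}, and the last two papers also bound
$\sup_x\tau_t(x)$ for spread-out models. The inductive method used there gives a
local limit theorem after averaging over a ball of diverging radius \cite{HS02}.
Chen and Sakai \cite{CS11} found the asymptotics of the spatial moments for
spread-out oriented percolation. Sakai and Slade \cite{SS19} proved that
\begin{equation}\label{e:SS}
  \sum_{x\in\Z^d}|x|^s\tau_t(x)\le c_s t^{s/2}\qquad(s\ge0,\ t\ge1)
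\end{equation}
for the contact process, oriented percolation and lattice trees, when the step
distribution is sufficiently spread out and has all moments. This estimate is an
input to the work of Holmes and Perkins \cite{HP20} on the scaling limit of the
range, which in turn upgrades it to an asymptotic formula. The nearest-neighbour
case is left open in \cite{SS19}.

For the contact process and oriented percolation, we replace \eqref{e:SS} by
pointwise asymptotic formulas, in both the diffusive and the large deviation
regimes. To our knowledge these are new even for spread-out models. We also replace
the hypotheses of \cite{SS19} by necessary and sufficient ones: the triangle
condition takes the place of the spread-out assumption, and only the $s$-th moment
of the step distribution is needed for the $s$-th moment of $\tau_t$. The triangle
diagram is assumed finite, not small. We do not prove the conjecture that it is
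finite for every model with $d>4$. For lattice trees we prove only an upper bound.

The lace expansion enters only through the cited verifications of our hypotheses.
We write $\tau_t(x)$ as the partition function of a single self-interacting path,
show by a switching argument that the interaction has summable memory, and deduce
that the path has exact renewal times of positive density. Several of the tools are
classical. The passage from summable memory to renewal times follows
\cite{Berb87,CFF02}; it was applied to Ornstein--Zernike theory in \cite{OV18},
after the transfer operator approach of \cite{CIV03}. Our switching is in the
spirit of disagreement percolation \cite{Berg93}. The doubling argument for
moments goes back to \cite{Ibra75}, and extracting independent steps to prove a
local limit theorem goes back to \cite{McD79}. The closest recent work concerns
unoriented percolation. Blanc-Renaudie \cite{Blan26} proves a near-critical local
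limit theorem with no small parameter, assuming the $|x|^{2-d}$ decay of the
critical two-point function, and he too explores clusters in independent copies of
the configuration. Liu and Slade \cite{LS26} combine exponential tilts with the
lace expansion to obtain subcritical asymptotics. We use no results from these
two papers.

Throughout, $D$ is a probability distribution on $\Z^d$ with $D(0)=0$, invariant
under reflections and permutations of the coordinates. The \emph{spread-out}
distributions of \cite{SS19} are those with $D(x)$ proportional to $f(x/L)$ for
$x\ne0$, where $L$ is large and $f$ is a fixed bounded, symmetric, almost
everywhere continuous probability density with all moments finite.
We write $c,C$ for positive constants which may change from line to line.

\subsection{Oriented percolation and the contact process}

In oriented percolation, the bonds $((y,t),(z,t+1))$ of $\Z^d\times\{0,1,\dots\}$
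are open independently with probabilities $pD(z-y)$, where
$0\le p\le\|D\|_\infty^{-1}$. In the graphical construction of the contact process,
arrows from $y$ to $z$ occur at rate $pD(z-y)$ and recovery marks occur at each
site at rate $1$. We refer to arrows as open bonds. An open path moves forward in
time along open bonds and, for the contact process, along time lines without
crossing a recovery mark. A point $(x,t)$ is \emph{infected} if an open path leads
to it from $(0,0)$.

Let $\tau_t(x)$ be the probability that $(x,t)$ is infected. For oriented
percolation, times are integers and integrals over time are to be read as sums.
We fix $p=p_c$, the supremum of the values of $p$ for which
$\int_0^\infty\sum_x\tau_t(x)\,dt<\infty$. The \emph{triangle condition}
\cite{BA91,BW98} is
\begin{equation}\label{e:tri}
  \mathsf T=\int_0^\infty dt\int_0^t du\sum_{x\in\Z^d}(\tau_u*\tau_{t-u})(x)\,\tau_t(x)<\infty .
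\end{equation}
It follows from the two bounds
\begin{equation}\label{e:two}
  \|\tau_t\|_1\le C,\qquad \|\tau_t\|_\infty\le C(1+t)^{-d/2}
\end{equation}
when $d>4$. These bounds hold for both spread-out models when $L\ge L_0(d)$
\cite{HS03,HS04}; see \cite[Proposition~3.1]{SS19}. The triangle condition is also
known for the nearest-neighbour contact process in sufficiently high dimensions
\cite{Saka01}, and for oriented percolation with $D$ uniform on $\{-1,1\}^d$ and
$d\ge9$ \cite{CHK}. For nearest-neighbour oriented percolation on $\Z^d$ in high
dimensions, see \cite{NY93} and the discussion of its proof in \cite{CHK}.

The following notation accounts for periodicity. For the contact process, let
$\Lambda$ be the subgroup of $\Z^d$ generated by the support of $D$, and let
$\Lambda_t=\Lambda$. For oriented percolation, let $\Lambda$ be generated by the
differences of points of the support, and let $\Lambda_t=te+\Lambda$ for any $e$ in
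the support. Then $\tau_t$ vanishes outside $\Lambda_t$, and the index
$\kappa=[\Z^d:\Lambda]$ is finite. Our first main result is the following theorem.

\begin{theorem}\label{thm:main}
Consider the critical contact process or critical oriented percolation in dimension
$d>4$. Suppose that $D$ has finite variance and that \eqref{e:tri} holds.
There are constants $A,\sigma\in(0,\infty)$ with the following properties.

\noindent{\rm(i)} As $t\to\infty$,
\begin{equation}\label{e:llt}
  \sup_{x\in\Lambda_t}\Big|t^{d/2}\tau_t(x)
  -\frac{\kappa A}{(2\pi\sigma^2)^{d/2}}e^{-|x|^2/(2\sigma^2t)}\Big|\to0 .
\end{equation}
{\rm(ii)} Let $s\ge0$. If $\sum_x|x|^sD(x)<\infty$, then \eqref{e:SS} holds for
this $s$ and, with $\mathcal N$ a standard normal vector in $\R^d$,
\begin{equation}\label{e:mom}
  \lim_{t\to\infty}t^{-s/2}\sum_x|x|^s\tau_t(x)=A\sigma^s\,\E|\mathcal N|^s .
\end{equation}
Otherwise $\sum_x|x|^s\tau_t(x)=\infty$ for all $t\ge1$.
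\end{theorem}

The conclusions imply \eqref{e:two}, so they are equivalent to the triangle
condition. Part (ii) contains \cite[Theorems~1.1--1.2]{SS19}; for the contact
process at times $t<1$, use $\tau_t\le e\,\tau_1$.

\subsection{Large deviations and Gaussian bounds}

Let $\Theta$ be the interior of the set of $\theta\in\R^d$ with
$\sum_xe^{\theta\cdot x}D(x)<\infty$. It is convex, and it contains $0$ unless it
is empty.

\begin{theorem}\label{thm:ld}
Assume the hypotheses of Theorem~\ref{thm:main}, and suppose that $0\in\Theta$.

\noindent{\rm(i)} There are a continuous function $A:\Theta\to(0,\infty)$ and a
$C^2$ function $\psi:\Theta\to\R$, with $\psi(0)=0$ and positive definite Hessian,
such that, uniformly on compact subsets of $\Theta$,
\begin{equation}
  \sum_xe^{\theta\cdot x}\tau_t(x)=A(\theta)e^{t\psi(\theta)}\big(1+O(t^{-1/2})\big).
\end{equation}
{\rm(ii)} The set $\mathcal V=\nabla\psi(\Theta)$ is an open neighbourhood of $0$.
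As $t\to\infty$, uniformly for $x\in\Lambda_t$ with $x/t$ in a compact subset of
$\mathcal V$,
\begin{equation}\label{e:ld}
  \tau_t(x)\sim\frac{\kappa A(\theta)}{(2\pi t)^{d/2}\sqrt{\det\nabla^2\psi(\theta)}}\,
  e^{-\theta\cdot x+t\psi(\theta)},\qquad\text{where }\nabla\psi(\theta)=x/t .
\end{equation}
{\rm(iii)} If $D$ has finite support, then $\mathcal V=\R^d$ for the contact
process, and $\mathcal V$ is the interior of the convex hull of the support of $D$
for oriented percolation.
\end{theorem}

\begin{cor}\label{cor:gauss}
Under the hypotheses of Theorem~\ref{thm:ld},
\begin{align}
  \tau_t(x)&\le Ct^{-d/2}e^{-c\min\{|x|^2/t,\,|x|\}}&&(t\ge1,\ x\in\Z^d),\\
  \tau_t(x)&\ge ct^{-d/2}e^{-C|x|^2/t}&&(t\ge C,\ x\in\Lambda_t,\ |x|\le ct).
\end{align}
\end{cor}

\subsection{Lattice trees}

Let $D$ be spread out, with $f$ supported in $[-\frac12,\frac12]^d$. Give a finite
tree in $\Z^d$ the weight $\prod p_cD(y-z)$, with one factor for each bond
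$\{y,z\}$. Here $p_c$ is the radius of convergence of the generating function of
trees containing $0$. Let $\tau_n(x)$ be the total weight of the trees which
contain $0$ and $x$ at tree distance $n$. For $d>8$ and $L\ge L_0(d)$, it is known
that $\tau_0(0)<\infty$ and that, for $n\ge1$,
\begin{equation}\label{e:ltin}
  \|\tau_n\|_1\le C,\qquad\sum_x|x|^2\tau_n(x)\le Cn,\qquad\|\tau_n\|_\infty\le Cn^{-d/2};
\end{equation}
see \cite{Holm08} and \cite[Section~1.4 and Proposition~4.1]{SS19}.

\begin{theorem}\label{thm:lt}
For these lattice trees, with $d>8$ and $L\ge L_0(d)$,
\begin{equation}
  \tau_n(x)\le Cn^{-d/2}e^{-c|x|^2/n}\qquad(n\ge1,\ x\in\Z^d).
\end{equation}
\end{theorem}

Summation over $x$ gives \cite[Theorem~1.3]{SS19} with $c_s=(Cs)^{s/2}$ for
$s\ge1$. This is the growth in $s$ of the moments of a Gaussian.

\section{Sufficient condition on path measures}\label{sec:suff}

In Sections~\ref{sec:suff}--\ref{sec:ren} we assume the hypotheses of
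Theorem~\ref{thm:main}. This section states the key proposition and deduces
Theorems~\ref{thm:main}--\ref{thm:ld} from it.

\subsection{The ancestral path}

We use a time unit $h$, with $h=1$ for oriented percolation and $h\in[1,2]$ for the
contact process. Every time $t\ge1$ is of the form $nh$. \emph{Block} $s$ is the
time interval $((s-1)h,sh]$.

A \emph{letter} $\xi$ is a path of duration $h$ from the origin, and $X(\xi)$ is
its endpoint. For oriented percolation a letter is a single step, and we put
$q(\xi)=pD(\xi)$ and $N(\xi)=1$. For the contact process, $q$ is $e^{(p-1)h}$ times
the law of the random walk which makes $D$-distributed jumps at rate $p$, and
$N(\xi)$ is one plus the number of jumps. A \emph{word} $\omega=\xi_1\cdots\xi_n$
is identified with the concatenated right-continuous path, and with its graph in
space-time. We write $N_i=N(\xi_i)$, and we also write $q$ for the product measure
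on words. Thus $q$ is the intensity measure of open paths from $(0,0)$. For a
function $G$ of letters, let $S^G=\sum_iG(\xi_i)$, and let $S=S^X$.

Every infected point has a unique \emph{ancestral path}, which is an open path
traced backwards as follows. For oriented percolation, fix a well-ordering $\prec$
of $\Z^d$. From $(z,t)$, follow the open bond with infected tail $(y,t-1)$ for
which $z-y$ is least. For the contact process, go down the time line to the most
recent incoming arrow with an infected tail, cross it, and repeat until time $0$.

Fix a word $\omega$. For oriented percolation, the \emph{competing bonds} are the
bonds $((y,t-1),(\omega_t,t))$ with $\omega_t-y\prec\omega_t-\omega_{t-1}$. For the
contact process, they are the arrows with head on $\omega$, other than those used
by $\omega$. A \emph{branch} is an open path which starts by leaving $\omega$ and
does not meet $\omega$ again. It leaves along an open bond or, for the contact
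process, by staying at $\omega_{t-}$ when $\omega$ jumps at time $t$. Its
\emph{label} is the block which contains the time of its first point off $\omega$.
A \emph{hit} is an open competing bond whose tail lies on a branch. The block of a
hit is the block containing the time of its head. Let $W(\omega)$ be the
probability that there is no hit, with $W=1$ for the empty word.

If $\omega$ is open, then the infected points off $\omega$ are exactly the points
of branches. Hence $\omega$ is the ancestral path of its endpoint if and only if it
is open and there is no hit. Neither branches nor hits use the bonds or marks on
$\omega$ itself. By independence, and by the Mecke formula \cite{LP17} for the
contact process,
\begin{equation}\label{e:rep}
  \tau_{nh}(x)=\int W(\omega)\1_{\{S=x\}}\,q(d\omega),
\end{equation}
where the integral is over words of $n$ letters. If we ignore the hits which link
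two parts of a word, then independence gives
\begin{equation}\label{e:sub}
  W(\alpha\gamma)\le W(\alpha)W(\gamma).
\end{equation}
Similarly, $\tau_{t+u}\le\tau_t*\tau_u$.

We consider two kinds of tilt. Either $F=X$ and $\theta$ ranges over a compact
subset of $\Theta\cup\{0\}$, or $F$ is a truncation $X^K=X\1_{\{|X|\le K\}}$ and
$\theta$ ranges over any compact set. Let $q_\theta=e^{\theta\cdot F}q$ on letters.
On words of $n$ letters, define
\begin{equation}
  Z_n=Z_n(\theta)=\int W\,dq_\theta,\qquad\mu_n=Z_n^{-1}Wq_\theta ,
\end{equation}
and let $\nu_n$ be the law of $S$ under $\mu_n$. \emph{All estimates below are
uniform in $\theta$ and $h$}; constants may depend on $D$, $F$ and the compact set.
Note that $\int e^{uN}dq_\theta\le C_u$ for every $u>0$. Let $\|k\|_*$ be the
distance from $k\in\R^d$ to the lattice
$\Lambda^*=\{k:k\cdot x\in2\pi\Z\text{ for all }x\in\Lambda\}$, and let
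$\hat\nu(k)=\sum_x\nu(x)e^{ik\cdot x}$.

\begin{prop}\label{prop:key}
{\rm(i)} We have $c\le Z_1\le C$ and $cZ_mZ_n\le Z_{m+n}\le Z_mZ_n$. Also,
$1\le Z_n(0)\le C$.

\noindent{\rm(ii)} We have $\|\nu_n\|_\infty\le Cn^{-d/2}$. Moreover
$\nu_n=\nu_n'+\nu_n''$, with nonnegative summands which obey
\begin{equation}
  |\hat\nu_n'(k)|\le e^{-cn\|k\|_*^2},\qquad
  \|\nu_n''\|_1+n^{d/2}\|\nu_n''\|_\infty\to0 .
\end{equation}
{\rm(iii)} Under $\mu_n$, the joint law of $(\xi_i)_{i\le a}$ and
$(\xi_i)_{i>a+\ell}$ is within $C\ell^{-1/2}$ of the product of its marginals, in
total variation.

\noindent{\rm(iv)} Let $m,n\ge\ell\ge1$ and $j\ge0$, and let $\rho_n$ be the law of
$S^G$ under $\mu_n$, for any $G$. Then
\begin{equation}
  \Big|\log\frac{Z_{m+j}Z_n}{Z_mZ_{n+j}}\Big|
  +\|\rho_{m+j}*\rho_n-\rho_m*\rho_{n+j}\|_{\rm TV}\le C\ell^{-1/2}.
\end{equation}
\end{prop}

The proposition is proved in Section~\ref{sec:ren}. By (i) and \eqref{e:sub}, for
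disjoint intervals $I,J\subset[1,n]$,
\begin{equation}\label{e:dom}
  \text{the law of }\big((\xi_i)_{i\in I},(\xi_i)_{i\in J}\big)\text{ under }\mu_n
  \text{ is at most }C\mu_{|I|}\otimes\mu_{|J|}.
\end{equation}
Also $\mu_1\le Cq_\theta$.

\subsection{Moments and limit theorems}

\begin{lemma}\label{lem:mom}
Let $s\ge2$, let $G$ be real-valued, and let $S_I=\sum_{i\in I}G(\xi_i)$ for an
interval $I\subset[1,n]$. Under $\mu_n$,
\begin{equation}
  \|S_I-\E S_I\|_s\le C_s|I|^{1/2}\|G\|_{L^s(q_\theta)} .
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\|G\|_{L^s(q_\theta)}=1$. Let $V(m)$ be the supremum of the
variance of $S_I$ over all $n$ and all $I$ with $|I|\le m$. By \eqref{e:dom} and
the triangle inequality, $V(m)\le Cm^2$.

Let $I,J$ have length at most $m$ and be separated by $\ell$ letters. The
difference between the joint law of their letters and the product of the marginals
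has a density $\varphi$ with respect to $\mu_{|I|}\otimes\mu_{|J|}$. By
\eqref{e:dom} and Proposition~\ref{prop:key}(iii), $|\varphi|\le C$ and
$\|\varphi\|_1\le C\ell^{-1/2}$, so $\|\varphi\|_2\le C\ell^{-1/4}$. We centre
$S_I,S_J$ at their means under $\mu_{|I|},\mu_{|J|}$ and apply the Cauchy--Schwarz
inequality. This gives $|\Cov(S_I,S_J)|\le C\ell^{-1/4}V(m)$. Removal of a middle
piece of length $\ell$ from an interval of length at most $2m$ now yields
\begin{equation}
  V(2m)^{1/2}\le(1+C\ell^{-1/4})(2V(m))^{1/2}+C\ell .
\end{equation}
With $m=2^j$ and $\ell=\lceil m^{1/4}\rceil$, the numbers
$w_j=(2^{-j}V(2^j))^{1/2}$ obey $w_{j+1}\le(1+C2^{-j/16})w_j+C2^{-j/4}$. They are
therefore bounded, which proves the case $s=2$.

Let $s>2$. By induction on $\lceil s\rceil$, we may assume that the centred moments
of order $s-1$ are $O(|I|^{(s-1)/2})$. Let $M(m)$ be the supremum of
$\E|S_I-\E S_I|^s$ over $n$ and $|I|\le m$, so that $M(1)\le C$. We apply
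\[
  |x+y|^s\le|x|^s+|y|^s+C_s(|x|^{s-1}|y|+|x||y|^{s-1})
\]
to the centred sums over two adjacent intervals of length at most $m$. By
\eqref{e:dom} and the case $s=2$, the means of $S_I$ under $\mu_n$ and $\mu_{|I|}$
differ by $O(m^{1/2})$. Hence \eqref{e:dom} bounds the expectations of the mixed
terms by $Cm^{s/2}$, and $M(2m)\le2M(m)+Cm^{s/2}$. Since $2<2^{s/2}$, this gives
$M(m)\le Cm^{s/2}$.
\end{proof}

\begin{lemma}\label{lem:clt}
There are functions $\psi_h$ and $A_h>0$ such that
\begin{equation}\label{e:Z}
  \log Z_n(\theta)=n\psi_h(\theta)+\log A_h(\theta)+O(n^{-1/2}).
\end{equation}
Suppose that $F=X^K$, or that $F=X$ and $\theta\in\Theta$. Then $A_h$ is
continuous, $\psi_h$ is $C^2$, the covariance matrix of $S^F$ under $\mu_n$ is
$n\nabla^2\psi_h(\theta)+O(n^{4/5})$, and for each $\lambda\in\R^d$,
\begin{equation}\label{e:mgf}
  \log\E_{\mu_n}e^{\lambda\cdot(S^F-n\nabla\psi_h(\theta))/\sqrt n}
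  =\tfrac12\lambda\cdot\nabla^2\psi_h(\theta)\lambda+o(1).
\end{equation}
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:key}(i), $\psi_h=\lim n^{-1}\log Z_n$ exists and
$f_n=\log Z_n-n\psi_h$ is bounded. By (iv),
$f_{m+j}-f_m=f_{n+j}-f_n+O(m^{-1/2})$ for all $n\ge m$. We average over
$n=m,m+j,m+2j,\dots$. The right-hand side telescopes, and we obtain
$f_{m+j}-f_m=O(m^{-1/2})$. This proves \eqref{e:Z}.

For the other assertions, $F$ has all moments under $q_\theta$. Let $v_n$ be the
variance of $e\cdot S^F$ under $\mu_n$, for a unit vector $e$. The variance of a law
$\rho$ is $\frac12\iint(x-y)^2\rho(dx)\rho(dy)$. By (iv), the Cauchy--Schwarz
inequality, and Lemma~\ref{lem:mom} with $s=4$,
\begin{equation}\label{e:four}
  |v_{m+j}+v_n-v_m-v_{n+j}|\le C(m+n+j)\ell^{-1/4}\qquad(m,n\ge\ell).
\end{equation}
Given $m,n$, put $M=m+n$ and $\ell=\lceil M^{4/5}\rceil$. We claim that
\[
  v_{m+n}=v_m+v_{n+\ell}+O(M^{4/5}),\qquad v_{n+\ell}=v_n+O(M^{4/5})
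\]
when $m\ge n$. Since $v_i\le Ci$, the first claim is trivial if $m<\ell$ and the
second is trivial if $n<\ell$. Otherwise they follow from \eqref{e:four} with
$(m,j,n)$ replaced by $(m,n,\ell)$ and by $(n,\ell,\ell)$, respectively. Thus
$v_{m+n}=v_m+v_n+O((m+n)^{4/5})$. It follows that $u_n=\lim_i2^{-i}v_{2^in}$ exists,
equals $v_n+O(n^{4/5})$, and is additive in $n$. So $v_n=nu_1+O(n^{4/5})$.

The covariance matrix of $S^F$ is $\nabla^2\log Z_n$. We have shown that
$n^{-1}\nabla^2\log Z_n$ converges locally uniformly, so $\psi_h$ is $C^2$ and the
limit is $\nabla^2\psi_h$. For fixed $n$, the derivatives of $\log Z_n$ are locally
bounded uniformly in $h$. Since our limits are uniform, the families $\psi_h$,
$\nabla^2\psi_h$ and $\log A_h$ are locally equicontinuous in $\theta$. Now
\eqref{e:mgf} follows from \eqref{e:Z} at $\theta$ and $\theta+\lambda/\sqrt n$,
by Taylor's theorem.
\end{proof}

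\begin{lemma}\label{lem:llt}
Consider a sequence of values of $(n,\theta,h)$ with $n\to\infty$, and vectors
$x_n\in\R^d$. Suppose that $(S-x_n)/\sqrt n$ converges in law under $\mu_n$ to a
centred normal vector with covariance $\Sigma$. Then $\Sigma$ is positive definite
and, with $\phi_\Sigma$ the density of the limit,
\begin{equation}
  \sup_{x\in\Lambda_{nh}}\big|n^{d/2}\nu_n(x)-\kappa\,\phi_\Sigma\big((x-x_n)/\sqrt n\big)\big|\to0 .
\end{equation}
\end{lemma}

\begin{proof}
Since $\|\nu_n''\|_1\to0$, we have
$e^{-ik\cdot x_n/\sqrt n}\hat\nu_n'(k/\sqrt n)\to e^{-k\cdot\Sigma k/2}$.
Proposition~\ref{prop:key}(ii) shows that this limit is at most $e^{-c|k|^2}$, so
$\Sigma$ is positive definite. Let $\mathcal D=\{k:\|k\|_*=|k|\}$. This is a
fundamental domain of $\Lambda^*$, of volume $(2\pi)^d/\kappa$. For
$x\in\Lambda_{nh}$,
\[
  n^{d/2}\nu_n'(x)=\frac\kappa{(2\pi)^d}\int_{\sqrt n\,\mathcal D}
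  \hat\nu_n'(k/\sqrt n)\,e^{-ik\cdot x/\sqrt n}\,dk .
\]
The integrand is bounded by $e^{-c|k|^2}$. Dominated convergence gives the claim
for $\nu_n'$, and $n^{d/2}\|\nu_n''\|_\infty\to0$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:main}--\ref{thm:ld}}

For the contact process, we must check that the constants do not depend on $h$.
Suppose that $f$ is continuous on $[1,\infty)$ and that $f(nh)$ converges as
$n\to\infty$, uniformly in $h\in[1,2]$. The limit is continuous in $h$ and agrees
at values of $h$ with rational ratio, so it is constant. We apply this to weighted
sums of $\tau_t(x)$. These are continuous in $t$ by dominated convergence, because
$\tau_t\le e^T\tau_T$ for $t\le T$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\theta=0$, so that $\tau_{nh}=Z_n\nu_n$ and $\E S=0$. By \eqref{e:Z},
Proposition~\ref{prop:key}(i) and the above observation,
$\sum_x\tau_t(x)\to A\in(0,\infty)$.

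Let $s\ge2$ be such that $D$ has a finite $s$-th moment, and let
$Y_K=S^{X^K}-\E S^{X^K}$. Lemma~\ref{lem:mom} gives \eqref{e:SS}, and also
\begin{equation}\label{e:trunc}
  n^{-1/2}\|S-Y_K\|_s\le C_s\|X-X^K\|_{L^s(q)} .
\end{equation}
The right-hand side tends to $0$ as $K\to\infty$, uniformly in $h$. By
Lemma~\ref{lem:clt} with $F=X^K$, the covariance of $Y_K/\sqrt n$ converges
uniformly in $h$, and $Y_K/\sqrt n$ is asymptotically normal with convergence of
all moments. By \eqref{e:trunc} with $s=2$, the covariance of $S/\sqrt n$ also
converges uniformly in $h$. By the symmetry of $\tau_t$ and the above observation,
the limit is $h\sigma^2$ times the identity, with $\sigma$ independent of $h$.
By \eqref{e:trunc} again, $S/\sqrt{nh}$ converges in law to $\sigma\mathcal N$ along
any sequence of values of $h$, with convergence of absolute moments of order at
most $s$. This proves \eqref{e:mom}, including the orders below $2$, for which
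\eqref{e:SS} follows from Jensen's inequality. Lemma~\ref{lem:llt} gives
$\sigma>0$ and \eqref{e:llt}.

Finally, for each $t\ge1$ there are $c_t>0$ and $y$ with $\tau_t(x)\ge c_tD(x-y)$
for all $x$. To see this, use one step of variable length and keep the rest of the
path fixed. This proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ld} and Corollary~\ref{cor:gauss}]
Let $F=X$. By \eqref{e:rep},
\begin{equation}\label{e:untilt}
  Z_n(\theta)=\sum_xe^{\theta\cdot x}\tau_{nh}(x),\qquad
  \tau_{nh}(x)=e^{-\theta\cdot x}Z_n(\theta)\nu_n(x).
\end{equation}
By subadditivity, $\psi(\theta)=\lim t^{-1}\log\sum_xe^{\theta\cdot x}\tau_t(x)$
exists. So $\psi_h=h\psi$, and $A_h$ does not depend on $h$. Part (i) follows from
Lemmas~\ref{lem:clt}--\ref{lem:llt} and Proposition~\ref{prop:key}(i). In
particular $\nabla\psi$ is a homeomorphism of $\Theta$ onto an open set, and
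$\nabla\psi(0)=0$ by symmetry.

For (ii), it suffices to consider sequences along which $\theta$ and $h$ converge.
We have $x=n\nabla\psi_h(\theta)$. By \eqref{e:mgf}, Lemma~\ref{lem:llt} applies
with $x_n=x$, and \eqref{e:ld} follows from \eqref{e:untilt}.

For (iii), $\Theta=\R^d$. The inequality $\tau_n(nx)\ge\tau_1(x)^n$ gives
$\psi(\theta)\ge\theta\cdot x+\log\tau_1(x)$. If $v$ is interior to the convex hull
of the support of $\tau_1$, then $\psi(\theta)-\theta\cdot v\to\infty$ as
$|\theta|\to\infty$. This function therefore has a minimum, and $v\in\mathcal V$.
The support of $\tau_1$ is $\Lambda$ for the contact process, and is the support of
$D$ for oriented percolation. In the latter case, $\psi(\theta)$ is at most the
maximum of $\theta\cdot e$ over this support. By convexity, the open set
$\mathcal V$ is then contained in the convex hull.

For the corollary, \eqref{e:untilt} and Proposition~\ref{prop:key}(ii) give
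$\tau_t(x)\le Ct^{-d/2}e^{-\theta\cdot x+Ct|\theta|^2}$ for all small $\theta$.
The upper bound follows with $\theta=\epsilon x/\max\{t,|x|\}$ and $\epsilon$ small.
The lower bound follows from \eqref{e:ld}, since there $\psi(\theta)\ge0$ and
$|\theta|\le C|x|/t$ when $|x|/t$ is small.
\end{proof}

\section{Renewal structure: proof of Proposition~\ref{prop:key}}\label{sec:ren}

Let $a(t)=\|\tau_t\|_\infty$. Since $\tau_t\le\tau_u*\tau_{t-u}$, we have
$\mathsf T\ge\int t\|\tau_t\|_2^2\,dt$. By the Cauchy--Schwarz inequality,
$a(2t)\le\|\tau_t\|_2^2$, and for oriented percolation also
$a(2t+1)\le p\,a(2t)$. Therefore
\begin{equation}\label{e:a}
  \int_0^\infty(1+t)a(t)\,dt<\infty .
\end{equation}
This is the only consequence of the triangle condition that we use. Let
\begin{equation}
  b_j=\int_{j-1}^\infty a(t)\,dt\quad(j\ge1),\qquad b_0=1+b_1,\qquad
  \bar b_j=\sum_{i\ge j}b_i .
\end{equation}
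The sequence $b_j$ is decreasing and, by \eqref{e:a}, summable. For oriented
percolation, $a(n)\ge(p\|D\|_\infty)^n$, so \eqref{e:a} also implies that
$p\|D\|_\infty<1$.

\subsection{Branches in independent configurations}

Fix a word $\omega=\xi_1\cdots\xi_n$. Write $W[i,m]=W(\xi_i\cdots\xi_m)$ and
$H_s=\sum_{i\le s}N_ib_{s-i}$. Note that $H_s\ge N_sb_0\ge1$.

Let $\mathcal E_{s,j}$ be the event that a branch with label $s$ produces a hit in
some block $u\ge s+j$. We claim that, for $j\ge0$,
\begin{equation}\label{e:hit}
  \P(\mathcal E_{s,j})\le CN_sb_j,\qquad\P(\mathcal E_{s,j}^c)\ge e^{-CN_sb_j}.
\end{equation}
Branches do not use competing bonds. Given the branches with label $s$, let $Y$ be
the conditional expectation of the number of these hits. The conditional
probability that there is none equals $e^{-Y}$ for the contact process, and is at
least $e^{-CY}$ for oriented percolation because $p\|D\|_\infty<1$. For oriented
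percolation the branches start from a single point, and
$\E Y\le p\sum_{t\ge j}a(t)\le pb_j$. For the contact process they start from
$N_s-1$ jumps and from arrows of mean number $ph$. Each of these contributes at
most $pb_j$ to $\E Y$. So $\E Y\le CN_sb_j$, and \eqref{e:hit} follows from Markov's
and Jensen's inequalities. The point is that \eqref{e:hit} is uniform in the shape
of $\omega$.

Now let $\eta_1,\dots,\eta_n$ be independent configurations. For $s=n,n-1,\dots,1$,
let $\cC_s$ be the set of points on those branches in $\eta_s$ which have label $s$
and avoid $\cC_{s+1}\cup\dots\cup\cC_n$. We say that \emph{$s$ fails in block $u$}
if $\eta_s$ contains an open competing bond in block $u$ with tail in $\cC_s$. This
depends only on $\eta_s,\dots,\eta_u$, since sets with labels greater than $u$ lie
in later blocks. Let $\cA[i,m]$ be the event that no label in $[i,m]$ fails in a
block $u\le m$.

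\begin{lemma}\label{lem:label}
We have $\P(\cA[i,m])=W[i,m]$. For $i\le r\le m$, and conditionally on
$\eta_{r+1},\dots,\eta_n$, the probability that no label in $[i,r]$ fails in a
block $u\le m$ lies between
\begin{equation}
  W[i,r]\exp\Big(-C\sum_{s=i}^rN_sb_{r+1-s}\Big)\quad\text{and}\quad W[i,r].
\end{equation}
\end{lemma}

\begin{proof}
The conditioning fixes $B=\cC_{r+1}\cup\dots\cup\cC_n$, which lies in the blocks
after $r$. The sets $\cC_i,\dots,\cC_r$ are disjoint. Run time forward, and let each
point of $\cC_s$ read its outgoing bonds and recovery marks from $\eta_s$. Read the
bonds which leave $\omega$ in block $s$ from $\eta_s$ as well. The copy to be read
is determined by the past, so what is read has the law of a single configuration.
A branch which is stopped by a set $\cC_{s'}$ with $s'\le r$ is stopped at a point
which already belongs to $\cC_i\cup\dots\cup\cC_r$. Therefore this union and its
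failures have the same law as the points and hits of the branches, in a single
configuration, which have labels in $[i,r]$ and avoid $B$.

The probability that these branches produce no hit up to block $r$ is $W[i,r]$.
This gives the upper bound, and the first assertion when $r=m$. For the lower bound,
we intersect this event with the events $\mathcal E_{s,r+1-s}^c$ for $s\in[i,r]$.
All these events are decreasing in the bonds and increasing in the recovery marks.
The Harris--FKG inequality (see \cite{BG91,LP17} for continuous time) and
\eqref{e:hit} complete the proof.
\end{proof}

For a word $\alpha$ of $r$ letters, write $H(\alpha)=H_r$; let $H=0$ for the empty
word. By Lemma~\ref{lem:label} and \eqref{e:hit}, there is a constant $C_0$ with
\begin{equation}\label{e:super}
  W(\alpha\gamma)\ge e^{-C_0H(\alpha)}W(\alpha)W(\gamma),\qquad W(\xi)\ge e^{-CN(\xi)} .
\end{equation}
In particular $W>0$.

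\subsection{Switching}

Let $g(\omega)=W[1,n]/W[2,n]$, so that $W(\omega)=\prod_sg(\xi_s\cdots\xi_n)$. We
show that $g(\omega)$ depends only weakly on distant letters. Let $T_1,T_2,\dots$ be
independent exponential variables of mean $1$, and let $\lambda_s=e^{C_1H_s}$, with
$C_1$ a large constant. Define
\begin{equation}\label{e:pi}
  \pi(N_1,\dots,N_\ell)=\P\big(\text{for every }r\in[1,\ell]\text{ there is }
  s\in[1,r]\text{ with }T_s\le\lambda_sb_{r-s+1}\big).
\end{equation}
This function is increasing in each $N_i$, and is strictly less than $1$. We write
it as $\pi(\beta)$ when $\beta=\xi_1\cdots\xi_\ell$.

\begin{lemma}\label{lem:switch}
If $C_1$ is large enough, then for every word $\omega$ and every nonempty prefix
$\beta$ of $\omega$,
\begin{equation}
  1-\pi(\beta)\le\frac{g(\omega)}{g(\beta)}\le\frac1{1-\pi(\beta)} .
\end{equation}
\end{lemma}

\begin{proof}
Let $\beta$ have $\ell$ letters. Let $R_s$ be the largest $j$ such that
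$\mathcal E_{s,j}$ occurs in $\eta_s$, with $R_s=0$ if there is none. It depends
only on $\eta_s$, and $s$ cannot fail after block $s+R_s$. Take a second
independent family $\eta_1',\dots,\eta_n'$, with corresponding variables $R_s'$.
Call $r\in[1,\ell]$ a \emph{break} if $s+\max\{R_s,R_s'\}\le r$ for all $s\le r$.

If there is a break, let $r$ be the first one, and interchange $\eta_s$ and
$\eta_s'$ for all $s\le r$. This map preserves the product measure and the set of
breaks, and is an involution. When $r$ is a break, we have
$\cA[i,m]=\cA[i,r]\cap\cA[r+1,m]$ in both families, for $i\in\{1,2\}$ and
$m\in\{\ell,n\}$. The first factor depends only on the copies with index at most
$r$, and the second only on the others. So, on the event that a break exists, the
map carries $\cA[1,n]\times\cA[2,\ell]$ onto $\cA[2,n]\times\cA[1,\ell]$. Therefore
\begin{equation}\label{e:sw}
  W[1,n]\,W[2,\ell]\,(1-\pi')=W[2,n]\,W[1,\ell]\,(1-\pi''),
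\end{equation}
where $\pi'$ and $\pi''$ are the conditional probabilities that there is no break,
given these two product events. It suffices to prove that
$\pi',\pi''\le\pi(\beta)$.

Let $i\le s\le\ell$, and condition on $\cA[i,m]$ and on
$\eta_{s+1},\dots,\eta_n$. By Lemma~\ref{lem:label} with $r=s-1$, the conditional
density of $\eta_s$ is proportional to
\[
  w(\eta_s)\,\1\{s\text{ does not fail up to block }m\},\qquad\text{with }e^{-CH_s}\le w\le1 .
\]
(If $s=i$ then $w=1$.) On $\mathcal E_{s,0}^c$ the indicator equals $1$ and
$R_s=0$. By \eqref{e:hit}, the conditional probability that $R_s\ge j$, for
$j\ge1$, is thus at most
\begin{equation}\label{e:R}
  \min\{1-e^{-CH_s},\,e^{CH_s}b_j\}\le1-e^{-\lambda_sb_j/2}.
\end{equation}
For the last inequality, use the second term of the minimum when it is at most
$\frac12$ and the first term otherwise, and take $C_1$ large. The same bound holds
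when $s<i$, as $\eta_s$ is then unconditioned.

Reveal the pairs $(\eta_s,\eta_s')$ in decreasing order of $s$. By \eqref{e:R}, under
either conditioning, the variables $\max\{R_s,R_s'\}$ for $s\le\ell$ are
stochastically dominated by independent variables $R_s^*$ with
$\{R_s^*\ge j\}=\{T_s\le\lambda_sb_j\}$ for $j\ge1$. The absence of a break is an
increasing event, and its probability for $R^*$ is \eqref{e:pi}.
\end{proof}

\subsection{The number of jumps}

For oriented percolation $N_i=1$, and the next lemma is immediate from
\eqref{e:super}. For the contact process, we have to control the jumps of the path.

\begin{lemma}\label{lem:N}
We have $c\le Z_1\le C$ and $cZ_mZ_n\le Z_{m+n}\le Z_mZ_n$. Under $\mu_n$, the
conditional law of $\xi_i$ given $\xi_{i+1},\dots,\xi_n$ is at most $Cq_\theta$.
\end{lemma}

\begin{proof}
The upper bounds on $Z$ follow from \eqref{e:sub} and $W\le1$. Let
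$Z_n'=\int We^{-C_0H}dq_\theta$ and $Q_n=\max_{0\le m\le n}Z_m/Z_m'$, with
$Z_0=Z_0'=1$. By \eqref{e:super}, $Z_1\ge Z_1'\ge c$ and $Z_{m+n}\ge Z_m'Z_n$. Also,
\[
  e^{-C_0H(\alpha)}W(\alpha)\,e^{-C_0H(\xi)}W(\xi)\,W(\gamma)
  \le W(\alpha\xi\gamma)\le W(\alpha)W(\gamma).
\]
So the conditional law in question is at most
$(Z_{i-1}/Z_{i-1}'Z_1')\,q_\theta\le CQ_{n-1}q_\theta$. It remains to bound $Q_n$.

For any $u>0$, we have $\E e^{uN_i}\le C_uQ_{n-1}$ under $\mu_n$. Two applications
of Jensen's inequality give
\[
  Z_n/Z_n'=\big(\E e^{-C_0H_n}\big)^{-1}\le\exp\big(C_0\bar b_0\max_i\E N_i\big)
  \le(C_uQ_{n-1})^{C_0\bar b_0/u}.
\]
With $u=2C_0\bar b_0$, this shows that
$Q_n\le\max\{Q_{n-1},(C_uQ_{n-1})^{1/2}\}$. Hence $Q_n\le\max\{1,C_u\}$.
\end{proof}

By revealing the letters from right to left, we can therefore couple $\mu_n$ with an
i.i.d.\ sequence $(\tilde N_i)_{i\in\Z}$ of positive integers so that
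\begin{equation}\label{e:Nt}
  N_i\le\tilde N_i\quad(1\le i\le n).
\end{equation}
The law of $\tilde N_i$ has all exponential moments, and does not depend on
$n,\theta,h$.

We use the following elementary fact three times. Let $(I_r)_{r\in\Z}$ be a
stationary sequence of indicators with mean $\rho>0$, built from an i.i.d.\
sequence, with $I_r$ depending only on the coordinates up to $r$. Suppose that, for
each $\ell\ge1$, $I_r$ differs with probability at most $\epsilon_\ell$ from an
indicator which depends only on the coordinates in $(r-\ell,r]$. Then
$|\Cov(I_0,I_\ell)|\le\epsilon_\ell$, and Chebyshev's inequality gives
\begin{equation}\label{e:cheb}
  \P\Big(\sum_{r=1}^mI_r\le\frac{\rho m}2\Big)
  \le\frac8{\rho^2m}\Big(1+\sum_{\ell=1}^m\epsilon_\ell\Big).
\end{equation}

\begin{lemma}\label{lem:pi}
Let $\pi_\ell=\E\,\pi(\tilde N_1,\dots,\tilde N_\ell)$. Then
$\sum_\ell\pi_\ell<\infty$. If $\bar b_m=O(m^{-1/2})$, then
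$\sum_{\ell\ge m}\pi_\ell=O(m^{-1/2})$.
\end{lemma}

\begin{proof}
Take independent exponential variables $(T_s)_{s\in\Z}$, and now let
$\lambda_s=\exp(C_1\sum_{i\le s}\tilde N_ib_{s-i})$, with the sum over the infinite
past. Since $b$ is summable, $\E\lambda_s^2<\infty$. Let $I_r$ be the indicator that
$T_s>\lambda_sb_{r-s+1}$ for all $s\le r$. Its mean is
$\rho=\E\exp(-\sum_{s\le0}\lambda_sb_{1-s})>0$. For $s>-\ell$, define
$\lambda_s^{(\ell)}\le\lambda_s$ by omitting the terms with $i\le-\ell$.

The events $G_\ell=\{I_{-\ell}=1,\ I_{-\ell+1}=\dots=I_0=0\}$ are disjoint. The
event $G_\ell$ occurs if $I_{-\ell}=1$ and, for each $r\in(-\ell,0]$, there is
$s\in(-\ell,r]$ with $T_s\le\lambda_s^{(\ell)}b_{r-s+1}$. These two conditions are
independent, and have probabilities $\rho$ and $\pi_\ell$. Therefore
\begin{equation}\label{e:kac}
  \rho\sum_{\ell\ge m}\pi_\ell\le\P(I_{-m+1}=\dots=I_0=0)\le1 .
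\end{equation}
This proves the first assertion.

For the second, approximate $I_0$ by using only $s>-\ell$, and $\lambda^{(\ell)}$ in
place of $\lambda$. For $0\le j<\ell$,
\[
  \E\big[\lambda_{-j}-\lambda_{-j}^{(\ell)}\big]
  \le C_1\E\Big[\lambda_{-j}\sum_{i\le-\ell}\tilde N_ib_{-j-i}\Big]\le C\bar b_{\ell-j}.
\]
The approximation is thus wrong with probability at most
\[
  C\bar b_\ell+C\sum_{j<\ell}b_{j+1}\bar b_{\ell-j}\le C\bar b_{\lfloor\ell/2\rfloor}=O(\ell^{-1/2}).
\]
By \eqref{e:cheb}, the probability in \eqref{e:kac} is $O(m^{-1/2})$.
\end{proof}

\subsection{Cuts}

For a nonempty word $\beta$, let $\underline g(\beta)$ be the maximum of
$(1-\pi(\beta'))g(\beta')$ over the nonempty prefixes $\beta'$ of $\beta$, including
$\beta$ itself. It does not decrease when $\beta$ is extended. By
Lemma~\ref{lem:switch}, whenever $\beta$ is a prefix of $\omega$,
\begin{equation}\label{e:gl}
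  (1-\pi(\beta))^2g(\omega)\le\underline g(\beta)\le g(\omega).
\end{equation}

We attach a number $V_s\ge0$ to each letter, and write $y_s=(\xi_s,V_s)$. Let
\begin{equation}
  \Omega_n=\{(y_1,\dots,y_n):V_s\le g(\xi_s\cdots\xi_n)\text{ for all }s\}.
\end{equation}
The product measure $(q_\theta\otimes{\rm Leb})^{\otimes n}$ gives mass $Z_n$ to
$\Omega_n$. Let $\M_n$ be its normalised restriction to $\Omega_n$. Under $\M_n$,
the word has law $\mu_n$, and the variables $U_s=V_s/g(\xi_s\cdots\xi_n)$ are
independent, uniform on $[0,1]$, and independent of the word.

Call $r\in[0,n]$ a \emph{cut} if $V_s\le\underline g(\xi_s\cdots\xi_r)$ for all
$1\le s\le r$. This depends only on $y_1,\dots,y_r$. The upper bound of \eqref{e:gl}
and the monotonicity of $\underline g$ give the following renewal property.
\begin{itemize}
\item[(R)] Suppose that $r$ is a cut. Then $(y_1,\dots,y_n)\in\Omega_n$ if and only
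if $(y_{r+1},\dots,y_n)\in\Omega_{n-r}$. Also, $r+i$ is a cut of the first sequence
if and only if $i$ is a cut of the second.
\end{itemize}
By the lower bound of \eqref{e:gl}, $r$ is a cut whenever
\begin{equation}\label{e:suff}
  U_s\le(1-\pi(N_s,\dots,N_r))^2\quad\text{for all }1\le s\le r .
\end{equation}
Extend $(U_s)$ to an i.i.d.\ sequence on $\Z$, independent of the word and of the
sequence $\tilde N$ of \eqref{e:Nt}. Let $J_r$ be the indicator that
$U_s\le(1-\pi(\tilde N_s,\dots,\tilde N_r))^2$ for all $s\le r$. Then $J_r=1$
implies \eqref{e:suff}. By Lemma~\ref{lem:pi},
$\sum_{s\le r}\pi(\tilde N_s,\dots,\tilde N_r)$ is almost surely finite, and each
term is less than $1$. So $\E J_r>0$ and $\E J_{r-1}J_r>0$. If the condition
defining $J_r$ is imposed only for $s>r-\ell$, then $J_r$ changes with probability
at most
\begin{equation}\label{e:eps}
  \epsilon_\ell=2\sum_{j>\ell}\pi_j\to0 .
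\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
\emph{Part} (ii). Let $m=\lfloor n/2\rfloor$ and $\rho=\E J_0J_1$. Call
$r\in[1,m]$ \emph{free} if $r-1$ and $r$ are both cuts. Let $\mathcal G$ be the event
that more than $\rho m/2$ indices are free, and let
\[
  \nu_n'(x)=\M_n(S=x,\ \mathcal G),\qquad\nu_n''(x)=\M_n(S=x,\ \mathcal G^c).
\]

Condition on the set of cuts. By (R), the letters at the free indices are
independent of each other and of the remaining letters, with law proportional to
$\underline g(\xi)q_\theta(d\xi)$. For a single letter,
$\underline g(\xi)=(1-\pi(\xi))W(\xi)$, and this is bounded below when
$N(\xi)\le2$. So there is a fixed finite set $E$, whose differences generate
$\Lambda$, such that $X$ takes each value in $E$ with probability at least $c$ under
this law. The characteristic function $\varphi$ of $X$ then obeys
\[
  1-|\varphi(k)|^2\ge c\sum_{x,x'\in E}\big(1-\cos(k\cdot(x-x'))\big)\ge c\|k\|_*^2 .
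\]
Hence $|\hat\nu_n'(k)|\le e^{-cn\|k\|_*^2}$, and Fourier inversion gives
$\|\nu_n'\|_\infty\le Cn^{-d/2}$.

Write $\omega=\alpha\gamma$, where $\alpha$ has $m$ letters. Let $\chi(\alpha)$ be
the probability, over the $U_s$, that there are at most $\rho m/2$ indices
$r\in[1,m]$ for which \eqref{e:suff} holds at both $r-1$ and $r$. Then
$\M_n(\mathcal G^c\mid\omega)\le\chi(\alpha)$. We apply \eqref{e:Nt} for $\mu_m$, and
\eqref{e:cheb} with $I_r=J_{r-1}J_r$. By \eqref{e:eps}, we get
$\int\chi\,d\mu_m\le\delta_n$ with $\delta_n\to0$. By \eqref{e:sub} and
Lemma~\ref{lem:N},
\begin{equation}\label{e:bad}
  \|\nu_n''\|_1\le C\delta_n,\qquad\|\nu_n''\|_\infty\le C\delta_n\|\nu_{n-m}\|_\infty .
\end{equation}
Thus $\|\nu_n\|_\infty\le Cn^{-d/2}+C\delta_n\|\nu_{\lceil n/2\rceil}\|_\infty$. Since
$\delta_n\to0$, induction gives $\|\nu_n\|_\infty\le Cn^{-d/2}$. With \eqref{e:bad},
this proves (ii).

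\emph{Part} (i). By Lemma~\ref{lem:N}, only the bounds on $Z_n(0)$ remain. Let
$\theta=0$. If $Z_n<1$ for some $n$, then by continuity the same is true for some
$p>p_c$. For oriented percolation such values of $p$ are allowed, because
$p_c\|D\|_\infty<1$. Submultiplicativity would then make
$\int\sum_x\tau_t(x)\,dt$ finite at that $p$, which is impossible. So $Z_n\ge1$.

By Lemma~\ref{lem:N}, $\E_{\mu_n}|S|\le Cn$, and hence
$\|\nu_n\|_\infty\ge cn^{-d}$. Since $Z_n\nu_n=\tau_{nh}\le1$, it follows that
$Z_n\le Cn^d$. But $Z_{jn}\ge(cZ_n)^j$ for all $j$, so $cZ_n\le1$.

\emph{Parts} (iii)--(iv). By (i) and (ii) at $\theta=0$, we now know that
$a(t)\le Ct^{-d/2}$. Since $d\ge5$, this gives $\bar b_m=O(m^{-1/2})$. By
Lemma~\ref{lem:pi}, \eqref{e:eps} improves to $\epsilon_\ell=O(\ell^{-1/2})$.

Let $y,y'$ be independent with laws $\M_{n_1},\M_{n_2}$, and let
$a_1+\ell\le n_1$ and $a_2+\ell\le n_2$. Let $\mathcal B$ be the event that, for some
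$i\in[1,\ell]$, $a_1+i$ is a cut of $y$ and $a_2+i$ is a cut of $y'$. By
\eqref{e:cheb} with $I_i=J_{a_1+i}J'_{a_2+i}$, where $J'$ is the copy of $J$
associated with $y'$,
\begin{equation}\label{e:B}
  \P(\mathcal B^c)\le C\ell^{-1/2}.
\end{equation}
On $\mathcal B$, take the least such $i$, and interchange the parts of $y$ and $y'$
which follow these two cuts. By (R), this is a bijection onto the event $\mathcal B$,
with the same $a_1,a_2$, in
$\Omega_{n_2+a_1-a_2}\times\Omega_{n_1-a_1+a_2}$. It only permutes coordinates, so it
preserves the unnormalised product measure. It also preserves $S^G(y)+S^G(y')$.

For (iii), take $n_1=n_2=n$ and $a_1=a_2=a$. The map fixes the first $a$ letters of
$y$, and replaces its letters after $a+\ell$ by those of $y'$. So (iii) follows from
\eqref{e:B}.

For (iv), take $(n_1,n_2)=(m+j,n)$ and $(a_1,a_2)=(j,0)$. The new lengths are $n+j$
and $m$. By \eqref{e:B} on both sides,
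$Z_{m+j}Z_n(1-\epsilon)=Z_{n+j}Z_m(1-\epsilon')$ with
$0\le\epsilon,\epsilon'\le C\ell^{-1/2}$. Moreover, the two conditional laws of
$S^G(y)+S^G(y')$ given $\mathcal B$ are equal. This proves (iv) for large $\ell$. For
bounded $\ell$ it follows from (i).
\end{proof}

\section{Lattice trees: proof of Theorem~\ref{thm:lt}}

Consider a tree in which $0$ and $x$ are at distance $m+n+1$. We remove the
$(m+1)$-th bond of the path from $0$ to $x$, and ignore the mutual avoidance of the
two remaining trees. This gives $\tau_{m+n+1}\le\tau_m*p_cD*\tau_n$. For $n\ge1$,
the functions $\rho_n=p_cD*\tau_{n-1}$ therefore obey
\begin{equation}\label{e:rho}
  \rho_{m+n}\le\rho_m*\rho_n,\qquad\tau_n\le\tau_0(0)\rho_n .
\end{equation}
By \eqref{e:ltin}, there is $K\ge1$ such that $\|\rho_n\|_1\le K$,
$\sum_x|x|^2\rho_n(x)\le Kn$ and $\|\rho_n\|_\infty\le Kn^{-d/2}$. Also $\rho_n(x)=0$
unless $|x|\le Cn$.

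\begin{lemma}\label{lem:lt}
Let $B=(2eK)^2$. For small enough $\lambda>0$,
\begin{equation}
  \sum_xe^{\lambda|x|/\sqrt n}\rho_n(x)\le B\qquad(n\ge1).
\end{equation}
\end{lemma}

\begin{proof}
We use induction on $n$. The case $n=1$ holds for small $\lambda$, since $\rho_1$
has finite support. Let $n\ge2$ and $\zeta=\sqrt{2/3}$. Both
$m=\lfloor n/2\rfloor$ and $m=\lceil n/2\rceil$ satisfy $m\le\zeta^2n$. By
Chebyshev's inequality, the set $\{|x|>\sqrt m/\lambda\}$ has $\rho_m$-mass at most
$K\lambda^2$. We apply H\"older's inequality and the induction hypothesis on this
set, and obtain
\[
  \sum_xe^{\lambda|x|/\sqrt n}\rho_m(x)\le\sum_xe^{\zeta\lambda|x|/\sqrt m}\rho_m(x)
  \le eK+(K\lambda^2)^{1-\zeta}B^\zeta\le2eK .
\]
The last inequality holds for small $\lambda$, independently of $n$. By
\eqref{e:rho}, the sum for $\rho_n$ is at most the product of two such sums.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lt}]
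Let $0<|\theta|\le\lambda$, and divide $n$ into $\lceil n/j\rceil$ parts of size at
most $j=\lfloor\lambda^2/|\theta|^2\rfloor$. By \eqref{e:rho} and
Lemma~\ref{lem:lt},
\[
  \sum_xe^{\theta\cdot x}\rho_n(x)\le B^{\lceil n/j\rceil}\le Be^{C|\theta|^2n}.
\]
For $n\ge2$, we use
$\rho_n(x)\le\sum_y\rho_{\lfloor n/2\rfloor}(y)\rho_{\lceil n/2\rceil}(x-y)$. In each
term, at least one of $\theta\cdot y$ and $\theta\cdot(x-y)$ is at least
$\theta\cdot x/2$. We apply the exponential moment bound to that factor and the
supremum bound to the other. The result is
\[
  \rho_n(x)\le Cn^{-d/2}e^{-\theta\cdot x/2+C|\theta|^2n}.
\]
We may assume that $|x|\le Cn$, so we can take $\theta=\epsilon x/n$ with $\epsilon$
small and fixed. (For $x=0$, use the supremum bound.) With \eqref{e:rho}, this
proves the theorem for $n\ge2$. The case $n=1$ is immediate.
\end{proof}

\end{document}
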